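\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[round]{natbib}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem*{problem*}{Problem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\boldsymbol{1}}
\newcommand{\tmix}{t_{\rm mix}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\gen}{\mathcal{L}}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}

\title[Cut-off for the hard-core model]{Glauber dynamics for the
hard-core model on bipartite graphs: cut-off up to the uniqueness
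threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Glauber dynamics for the hard-core model on bipartite
graphs of maximum degree $\Delta$. For every fugacity below the tree
uniqueness threshold $\lambda_c(\Delta)$, we prove a cut-off with a
bounded window in continuous time, from the worst starting state and
from every other one. Nothing is assumed about the growth or the
symmetry of the graph, and the threshold is best possible. The same
holds for graphs without short odd cycles. For these graphs, this solves
a problem of Salez. The proof shows that disagreements in the grand
coupling die out exponentially fast, uniformly in the starting states,
and converts this into a variance bound for all observables.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Hard-core model and Glauber dynamics}

Let $G=(V,E)$ be a graph with $n$ vertices, and let $\Omega$ be the
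collection of its independent sets. The \emph{hard-core model} with
\emph{fugacity} $\lambda>0$ is the probability measure
\[
  \pi(I)=\frac{\lambda^{|I|}}{Z(\lambda)},\qquad I\in\Omega .
\]
The vertices of $I$ are called \emph{occupied}, and we put
$\eta_v(I):=\one\{v\in I\}$.

In the \emph{Glauber dynamics} $(X_t)_{t\ge0}$, each vertex is updated at
rate one. An update first vacates the vertex. If no neighbor is occupied,
it then occupies the vertex with probability $p:=\lambda/(1+\lambda)$.
This chain is irreducible and reversible for $\pi$. Its generator is
denoted by $\gen$ and its semigroup by $(P_t)$. The subscript in $\P_I$
and $\var_I$ indicates that $X_0=I$.

\subsection{Fast mixing and cut-off}

Put
\[
  d_I(t):=\|\P_I(X_t\in\cdot)-\pi\|_{\rm TV},\qquad
  d(t):=\max_{I\in\Omega}d_I(t),
\]
and let $\tmix:=\min\{t: d(t)\le1/4\}$. Along a sequence of graphs, there
is a \emph{cut-off with bounded window} if $\tmix\to\infty$ and
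\[
  \lim_{s\to\infty}\liminf_{n\to\infty}d(\tmix-s)=1,\qquad
  \lim_{s\to\infty}\limsup_{n\to\infty}d(\tmix+s)=0 .
\]
Replacing $d$ by $d_I$ defines $\tmix(I)$, and cut-off from a given
sequence of starting states.

For $\Delta\ge3$, the uniqueness threshold of the $\Delta$-regular tree is
\[
  \lambda_c(\Delta):=\frac{(\Delta-1)^{\Delta-1}}{(\Delta-2)^{\Delta}} .
\]
Following the work of \citet{W} and \citet{ALO}, it was proved by
\citet{CLV2} that $\tmix=O(\log n)$ on all graphs of maximum degree
$\Delta$ when $\lambda<\lambda_c(\Delta)$. Slightly above
$\lambda_c(\Delta)$, mixing on random $\Delta$-regular bipartite graphs
takes exponential time \citep{MWW}. The range of fast mixing is therefore
known, and it is the same for bipartite graphs as for general ones. Our
subject is the following question.

\begin{problem*}[{\citealp[Problem 2.9]{S}}]
Prove that the Glauber dynamics for the hard-core model on graphs of
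bounded degree has a cut-off in the whole regime of rapid mixing.
\end{problem*}

Earlier results restrict either the geometry or the fugacity.
\citet{LS14} proved cut-off on lattice boxes. On bipartite lattices their
method covers the strong spatial mixing regime, but it needs balls to
grow sub-exponentially. On general graphs, information percolation
\citep{LS17} is confined to weak interactions. The widest range we know of
there is $\lambda\le1/\Delta$. It was obtained by \citet{PS25} from
non-negative Bakry--\'Emery curvature, and \citet{PS26} showed that
positive curvature gives a bounded window. For cubic graphs this range is
$\lambda\le1/3$, whereas $\lambda_c(3)=4$.

\subsection{Results}

We solve the problem for bipartite graphs, and more generally for graphs
without short odd cycles.

\begin{maintheorem}\label{thm.cutoff}
Let $\Delta\ge3$ and $0<\lambda<\lambda_c(\Delta)$. There are positive
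constants $g,c,C$, depending only on $\Delta$ and $\lambda$, with the
following property. If $G$ has $n\ge2$ vertices, maximum degree at most
$\Delta$, and no odd cycle shorter than $g$, then
\begin{equation}\label{eq.window}
  d_I(t+s)\le\frac{Ce^{-cs}}{\sqrt{1-d_I(t)}}
  \qquad\text{for all } I\in\Omega \text{ and } s,t\ge0,
\end{equation}
and $\frac12\log n-C\le\tmix\le C\log n$. Along any sequence of such
graphs with $n\to\infty$ there is a cut-off with bounded window, both in
the worst case and from every sequence of starting states.
\end{maintheorem}

\begin{remark}
The theorem includes all trees, all bipartite expanders and all graphs of
large girth with degrees at most $\Delta$. It does not include graphs with
short odd cycles, and for those the problem remains open.
\end{remark}

The plan of the proof comes from the analysis of the Curie--Weiss model by
\citet{LLP}. They showed that the grand coupling contracts, and deduced
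that the magnetization has variance of the equilibrium order at all
times. Chebyshev's inequality then keeps the chain far from equilibrium
for as long as the mean magnetization is large. We follow the same three
steps. However, the one-step contraction available to them fails well
below $\lambda_c$. Moreover, on a general graph there is no reduction to a
single statistic, so the variance bound has to apply to all observables.

Let $X^I_t$ be the chain started from $I$, where all starting states use
the same updates (see Section~\ref{sec.coupling}). Call $(I,J)$ a
\emph{$v$-pair} if $I,J\in\Omega$ and $I\sd J=\{v\}$. Define
\[
  A_t(v,u):=\max_{v\text{-pairs }(I,J)}\P\bigl(u\in X^I_t\sd X^J_t\bigr).
\]
For a non-negative matrix $A$, let $\|A\|$ be the largest of all its row
sums and column sums.

\begin{maintheorem}\label{thm.contraction}
Let $\Delta\ge3$ and $0<\lambda<\lambda_c(\Delta)$. There are positive
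constants $g,c_1,C_1$, depending only on $\Delta$ and $\lambda$, such that
on every graph of maximum degree at most $\Delta$ with no odd cycle
shorter than $g$,
\begin{equation}\label{eq.contraction}
  \|A_t\|\le C_1e^{-c_1t}\qquad\text{for all }t\ge0 .
\end{equation}
\end{maintheorem}

Thus path coupling \citep{BD}, applied over a time interval of constant
length, reaches the uniqueness threshold. The closest earlier result is
that of \citet{EHSVY}, whose coupling works for
$\lambda<(1-\delta)\lambda_c$ when the girth is at least $7$ and $\Delta$
is large in terms of $\delta$.

\begin{maintheorem}\label{thm.variance}
Suppose that $G$ has maximum degree at most $\Delta$ and that
\eqref{eq.contraction} holds. There are $c,C>0$, depending only on
$\Delta,c_1,C_1$, such that for all $f:\Omega\to\mathbb R$, all
$I\in\Omega$ and all $s,t\ge0$,
\[
  \var_I\bigl(P_sf(X_t)\bigr)\le Ce^{-cs}\var_I\bigl(f(X_{t+s})\bigr).
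\]
\end{maintheorem}

That an inequality of this form bounds the mixing window was discovered by
\citet{PS26}. They derive it from a Poincar\'e inequality for the law of
$X_t$, which curvature supplies. We derive it from the coupling.

Section~\ref{sec.prelim} collects preliminary facts. We prove
Theorem~\ref{thm.contraction} in Section~\ref{sec.contraction},
Theorem~\ref{thm.variance} in Section~\ref{sec.variance}, and
Theorem~\ref{thm.cutoff} in Section~\ref{sec.cutoff}. Two conjectures are
stated in Section~\ref{sec.conj}.

\section{Preliminaries}\label{sec.prelim}

All graphs have maximum degree at most $\Delta$. Unless stated otherwise,
$\lambda<\lambda_c(\Delta)$, and $c,C$ are positive constants which depend
only on $\Delta$ and $\lambda$ and may change from line to line. We write
$N[v]$ for the set consisting of $v$ and its neighbors, and call $v$
\emph{free} in $I$ if $I\cap N[v]=\varnothing$. A ball of radius $r$ has at
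most $\Delta^{r+1}$ vertices. Inequalities between matrices are entrywise.
The norm $\|\cdot\|$ is submultiplicative, and by Schur's test it dominates
the operator norm on $\ell^2(V)$.

\subsection{Grand coupling}\label{sec.coupling}

Let $\omega$ be a Poisson process of unit intensity on
$V\times[0,\infty)\times[0,1]$. At a point $(v,s,U)$ of $\omega$, every copy
of the chain applies, at time $s$, the map
\[
  \Phi_{v,U}(I):=
  \begin{cases}
    I\cup\{v\} & \text{if $U\le p$ and $I$ contains no neighbor of $v$},\\
    I\setminus\{v\} & \text{otherwise}.
  \end{cases}
\]
Put $\D_t(I,J):=X_t^I\sd X^J_t$.

Any $I,J\in\Omega$ are joined by a path $I=I_0,\dots,I_k=J$ in $\Omega$ whose
steps consist of one $v$-pair for each $v\in I\sd J$: first delete
$I\setminus J$, then add $J\setminus I$. We call such a path a
\emph{geodesic}. Clearly
\begin{equation}\label{eq.geodesic}
  \D_t(I,J)\subset\bigcup_{i=1}^k\D_t(I_{i-1},I_i),
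\end{equation}
so the Markov property gives $A_{s+t}\le A_sA_t$.

An \emph{update path} of length $k\ge0$ in $[0,t]$ is a walk
$v_0,\dots,v_k$ in $G$ such that $v_1,\dots,v_k$ are updated at increasing
times in $[0,t]$. Disagreements can spread only along update paths. The
expected number of update paths of length $k$ with a given first vertex,
or with a given last vertex, is at most $(\Delta t)^k/k!$. Hence, with
\[
  \psi_t(r):=\sum_{k\ge r}\frac{(\Delta t)^k}{k!}\le e^{e\Delta t-r},
\]
we have
\begin{equation}\label{eq.speed}
  \|A_t\|\le e^{\Delta t}\qquad\text{and}\qquad
  A_t(v,u)\le\psi_t(\dist(v,u)).
\end{equation}
For fixed $t$, the function $\psi_t$ decays faster than any exponential.

Suppose that $G$ is bipartite, with sides $V^+$ and $V^-$. Write
$I\preceq J$ if $I\cap V^+\subset J$ and $J\cap V^-\subset I$. Each map
$\Phi_{v,U}$ preserves this order. The largest state is $V^+$ and the
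smallest is $V^-$.

\subsection{Equilibrium estimates}

The assumption $\lambda<\lambda_c(\Delta)$ enters only through the following
known results.

\begin{proposition}\label{prop.known}
There are $C<\infty$ and $0<\kappa\le1$, depending only on $\Delta$ and
$\lambda$, such that the following hold on every graph.
\begin{enumerate}[\upshape(i)]
\item If $J,J'$ are independent subsets of $\Lambda\subset V$ and
$u\notin\Lambda$, then
\[
  \bigl|\pi(u\in I\mid I\cap\Lambda=J)-\pi(u\in I\mid I\cap\Lambda=J')\bigr|
  \le Ce^{-\kappa\dist(u,J\sd J')}.
\]
\item For all $v\in V$ and $r\ge0$,
\[
  \sum_{u:\,\dist(u,v)\ge r}
  \bigl|\pi(u\in I\mid v\in I)-\pi(u\in I\mid v\notin I)\bigr|
  \le Ce^{-\kappa r}.
\]
\item The spectral gap is at least $\kappa$, and
$d(t)\le C\sqrt n\,e^{-\kappa t}$. For all $\delta>0$ and all $f$,
\[
  \|P_tf\|_{L^{1+\delta e^{\kappa t}}(\pi)}\le\|f\|_{L^{1+\delta}(\pi)} .
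\]
\end{enumerate}
\end{proposition}

Part (i) is the strong spatial mixing theorem of \citet{W}. Part (ii) is
due to \citet{CLV1}. They show that the influence of $v$ on $u$ is the sum
of the influences of the root on the copies of $u$ in the tree of
self-avoiding walks from $v$, and that the total absolute influence on
level $k$ of that tree decays exponentially in $k$. \citet{CLV2} prove
approximate tensorization of entropy with a uniform constant. Since each
single-site conditional law is degenerate or Bernoulli$(p)$, this gives a
uniform log-Sobolev inequality. Part (iii) lists standard consequences of
that inequality \citep{G,DSC}.

Given $I\cap\Lambda$, the rest of $I$ is a hard-core configuration on an
induced subgraph. So Proposition~\ref{prop.known} also applies to these
conditional measures.

For $Q\subset V$, let $\pi_Q$ be the law of $I\cap Q$ under $\pi$.

\begin{lemma}\label{lem.energy}
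If $J,J'\subset Q$ are independent sets, then
$\pi_Q(J')\le C^{|J\sd J'|}\pi_Q(J)$. Consequently
$\pi_Q(J)\ge(2C)^{-|Q|}$.
\end{lemma}

\begin{proof}
Using a geodesic, it suffices to compare $J$ with $J\cup\{v\}$. Deleting
$v$ shows that $\pi_Q(J\cup\{v\})\le\lambda\pi_Q(J)$. The map
$I\mapsto(I\setminus N[v])\cup\{v\}$ shows that
$\pi_Q(J)\le\lambda^{-1}(1+\lambda)^\Delta\pi_Q(J\cup\{v\})$. For the last
claim, compare $J$ with a set of probability at least $2^{-|Q|}$.
\end{proof}

\subsection{A disagreement started in equilibrium}

When $v$ is free in $I$, put $\nabla_vf(I):=f(I\cup\{v\})-f(I)$. If $G$ is
bipartite, the two chains of a $v$-pair stay ordered, and so
\begin{equation}\label{eq.sign}
  \nabla_vP_t\eta_u(I)=\pm\,\P\bigl(u\in\D_t(I,I\cup\{v\})\bigr).
\end{equation}
The sign is $+$ when $u$ and $v$ are on the same side, and $-$ otherwise.
Define
\[
  \bar A_t(v,u):=\sum_{I:\ v\text{ free in }I}
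  \pi(I)\,\P\bigl(u\in\D_t(I,I\cup\{v\})\bigr).
\]

\begin{lemma}\label{lem.equilibrium}
There is a constant $0<c_0\le1$ such that $\|\bar A_t\|\le Ce^{-c_0t}$ on
every bipartite graph.
\end{lemma}

\begin{proof}
By reversibility,
\[
  -\pi(f\,\gen h)=p\sum_v\sum_{I:\ v\text{ free in }I}
  \pi(I)\,\nabla_vf(I)\,\nabla_vh(I).
\]
Taking $f=\eta_v$ and $h=P_t\eta_u$, and using \eqref{eq.sign}, we get
$-\frac{d}{dt}\cov_\pi(\eta_v,P_t\eta_u)=\pm p\bar A_t(v,u)$. Hence $\bar A_t$
is symmetric, and
\[
  p\int_t^\infty\bar A_s(v,u)\,ds=|\cov_\pi(\eta_v,P_t\eta_u)|
  \le\min\bigl\{e^{-\kappa t},\,|\cov_\pi(\eta_v,\eta_u)|\bigr\}.
\]
The first bound comes from the spectral gap. The second holds because the
left-hand side decreases in $t$. By Proposition~\ref{prop.known}(ii), the
sum of the right-hand side over $u$ is at most
$\Delta^{r+1}e^{-\kappa t}+Ce^{-\kappa r}$ for any $r\ge0$. With
$r=\kappa t/(2\log\Delta)$, this is at most $Ce^{-ct}$.

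By \eqref{eq.geodesic}, $\bar A_{t+1}\le\bar A_sA_{t+1-s}$ for
$t\le s\le t+1$. So \eqref{eq.speed} gives
\[
  \sum_u\bar A_{t+1}(v,u)\le e^{\Delta}\int_t^{t+1}\sum_u\bar A_s(v,u)\,ds
  \le Ce^{-ct}.
\]
Times less than $1$ are covered by \eqref{eq.speed}.
\end{proof}

\section{Contraction up to the uniqueness threshold}
\label{sec.contraction}

Until Section~\ref{sec.odd}, the graph is bipartite. We have to replace the
average over $I$ in Lemma~\ref{lem.equilibrium} by a maximum. After a
burn-in, the chain is close to equilibrium near any given vertex. This is
not enough, because a disagreement has exponentially many routes, and it
could survive along one where the chain happens to stay out of
equilibrium. We will show that, along a fixed route, this has an
exponential cost at each of many spatial scales, and that the costs
multiply.

\subsection{Tracks}

A \emph{track} of duration $t$ is a right-continuous map
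$\gamma:[0,t]\to V$ with finitely many jumps, each along an edge. It is
specified by a walk $v_0,\dots,v_k$ and jump times $t_1<\dots<t_k$. Let
$\mathfrak m_t$ be the measure on tracks which, on each walk, equals
$e^{-t}p^k\,dt_1\cdots dt_k$. For a function $F\ge0$ on tracks of duration
$t$, define the matrix
\[
  [F](v,u):=\int F(\gamma)\,\one\{\gamma(0)=v,\ \gamma(t)=u\}\,
  \mathfrak m_t(d\gamma).
\]
Then $\|[1]\|\le e^{\Delta t}$. If tracks are cut at a fixed time into two
pieces $\gamma_1,\gamma_2$, and $F(\gamma)=F_1(\gamma_1)F_2(\gamma_2)$, then
$[F]=[F_1][F_2]$.

Given a track $\gamma$, let $(\xi^I_s)$ start at $I$ and use the updates of
$\omega$, except that at time $s$ it ignores updates in $N[\gamma(s)]$.
Define
\[
  w(\gamma,I):=\P\bigl(\gamma(s)\text{ is free in }\xi^I_s
  \text{ for all }s\le t\bigr),\qquad
  \bar w(\gamma):=\sum_I\pi(I)\,w(\gamma,I).
\]
The next lemma is a discrete version of the representation of \citet{HS}.
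The commutation relation behind it is familiar from spectral gap
estimates; see, for example, \citet{KKO}.

\begin{lemma}\label{lem.tracks}
If $v$ is free in $I$, then
$\P(u\in\D_t(I,I\cup\{v\}))=[w(\cdot,I)](v,u)$. In particular,
$\bar A_t=[\bar w]$ and $A_t\le[\max_Iw(\cdot,I)]$.
\end{lemma}

\begin{proof}
Let $\gen^v$ be the generator with the updates in $N[v]$ removed. It
preserves the set of states in which $v$ is free. For such a state $I$,
\[
  \nabla_v\gen f(I)=\gen^v\nabla_vf(I)-\nabla_vf(I)
  -p\sum_{x\sim v:\ x\text{ free in }I}\nabla_xf(I).
\]
Indeed, updates outside $N[v]$ act in the same way on $I$ and on
$I\cup\{v\}$, and an update at $v$ merges the two states. An update at a
neighbor $x$ leaves $I\cup\{v\}$ unchanged, and adds $x$ to $I$ with
probability $p$ if $x$ is free in $I$.

Thus $h_t(v,I):=\nabla_vP_t\eta_u(I)$ solves a finite linear system of
differential equations, with $h_0(v,I)=\one\{v=u\}$. Iterating Duhamel's
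formula in the last term gives
\[
  h_t(v,I)=\int(-1)^{k(\gamma)}w(\gamma,I)\,
  \one\{\gamma(0)=v,\ \gamma(t)=u\}\,\mathfrak m_t(d\gamma),
\]
where $k(\gamma)$ is the number of jumps. All walks from $v$ to $u$ have the
same parity, so the claim follows from \eqref{eq.sign}.
\end{proof}

\subsection{Good starting states}

Fix $\ep\le c_0/(20\Delta)$ with $1/\ep$ a positive integer, and put
$M:=10\Delta$. For a large time $T$, write
\[
  q=q(T):=e^{\kappa\ep T/2}.
\]
Here and below, ``large'' means larger than a constant depending only on
$\Delta$ and $\lambda$. Let $B(\gamma,r)$ be the set of vertices within
distance $r$ of the range of $\gamma$.

We first show that $w(\gamma,I)$ obeys an equilibrium bound, unless $I$ has a
pattern near $\gamma$ whose stationary probability is doubly exponentially
small in $T$.

\begin{lemma}\label{lem.good}
For large $T$, there is a function $\hat w\ge0$ on tracks of duration $T$
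with the following properties.
\begin{enumerate}[\upshape(i)]
\item $\|[\hat w]\|\le e^{-c_0T/2}$.
\item If $\gamma$ has at most $T^2$ jumps and $Q\supset B(\gamma,MT)$, then the
set
\[
  \mathcal B(\gamma,Q):=\{I\cap Q:\ I\in\Omega,\ w(\gamma,I)>\hat w(\gamma)\}
\]
satisfies $\pi_Q(\mathcal B(\gamma,Q))\le e^{-q}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\gamma'$ be the track obtained from $\gamma$ by removing the first
$\ep T$ units of time, and define
\[
  \hat w(\gamma):=e^{(\Delta+1)\ep T+2}\bigl(\bar w(\gamma')+e^{-q}\bigr)
  +e^{-2\Delta T}.
\]
By Lemmas~\ref{lem.equilibrium} and \ref{lem.tracks},
\[
  \|[\hat w]\|\le e^{(\Delta+1)\ep T+2}
  \bigl(Ce^{\Delta\ep T-c_0(1-\ep)T}+e^{\Delta T-q}\bigr)+e^{-\Delta T}.
\]
The choice of $\ep$ now gives (i).

For (ii), put $h:=w(\gamma',\cdot)$. With probability at least
$e^{-(\Delta+1)\ep T}$, there is no update for $\xi^I$ to ignore before time
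$\ep T$. This event is independent of $\xi^I$, and on it
$X^I_{\ep T}=\xi^I_{\ep T}$. Therefore
\begin{equation}\label{eq.compare}
  w(\gamma,I)\le\E\,h(\xi^I_{\ep T})\le e^{(\Delta+1)\ep T}P_{\ep T}h(I).
\end{equation}
Apply Proposition~\ref{prop.known}(iii) with $\delta=1/q$. As $0\le h\le1$,
\[
  \|P_{\ep T}h\|_{L^q(\pi)}\le\bar w(\gamma')^{q/(q+1)}
  \le e\bigl(\bar w(\gamma')+e^{-q}\bigr).
\]
(For the last step, treat the cases $\bar w(\gamma')\ge e^{-q}$ and
$\bar w(\gamma')<e^{-q}$ separately.) Markov's inequality for the $q$-th
moment, together with \eqref{eq.compare}, yields
\begin{equation}\label{eq.rare}
  \pi\bigl(I:\ w(\gamma,I)>\hat w(\gamma)-e^{-2\Delta T}\bigr)\le e^{-q}.
\end{equation}
Suppose that $I\cap Q=I'\cap Q$. Then $\xi^I$ and $\xi^{I'}$ agree on
$B(\gamma,1)$ throughout $[0,T]$, unless an update path of length at least
$MT-1$ ends in that set. So
\[
  |w(\gamma,I)-w(\gamma,I')|\le(T^2+1)(\Delta+1)\,\psi_T(MT-1)
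  \le e^{-2\Delta T}.
\]
It follows that every $I'$ with $I'\cap Q\in\mathcal B(\gamma,Q)$ belongs to
the event in \eqref{eq.rare}.
\end{proof}

\subsection{A single scale}

The next lemma guarantees good states along a track without using any of
the updates close to the track. It compares the dynamics with its extremal
versions in a neighborhood, as in \citet{MS}.

\begin{lemma}\label{lem.scale}
There are constants $0<\rho<K$ and an integer $L$, divisible by $1/\ep$,
such that the following holds for large $T$. Let $\gamma$ be a track of
duration $LT$ with at most $T^2$ jumps, cut into consecutive pieces
$\gamma_0,\dots,\gamma_{L-1}$ of duration $T$. There is an event
$\mathcal G$, determined by the updates in
\[
  B(\gamma,KT)\setminus B(\gamma,\rho T)
\]
during $[0,LT]$, such that $\P(\mathcal G^c)\le e^{-\kappa\ep T/10}$ and, on
$\mathcal G$,
\[
  w(\gamma_i,\xi^I_{iT})\le\hat w(\gamma_i)
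  \qquad\text{for all }I\in\Omega\text{ and }\ep L\le i<L .
\]
\end{lemma}

\begin{proof}
Take $\rho:=\kappa\ep/(16\log\Delta)$. The constants $K>M$ and $L$ are chosen
below. Let
\[
  \Lambda:=B(\gamma,\rho T),\qquad Q:=B(\gamma,MT),\qquad R:=B(\gamma,KT).
\]
For large $T$,
\[
  |\Lambda|\le\Delta^{2\rho T}=q^{1/4},\qquad |Q|\le\Delta^{2MT},\qquad
  |R|\le\Delta^{2KT}.
\]
Let $(Z^\pm_s)$ start at $V^\pm$ and use only the updates in
$R\setminus\Lambda$. Once $\rho T\ge1$, the process $\xi^I$ also uses all of
these updates. At all other vertices, $Z^\pm$ keep their extreme values.
Hence
\begin{equation}\label{eq.sandwich}
  Z^-_s\preceq\xi^I_s\preceq Z^+_s\qquad\text{for all $I$ and $s\le LT$}.
\end{equation}
Write $\mathcal B_i:=\mathcal B(\gamma_i,Q)$. Let $\mathcal G$ be the event
that, for each $i$ with $\ep L\le i<L$,
\begin{enumerate}[(a)]
\item $|(Z^+_{iT}\sd Z^-_{iT})\cap Q|\le\sqrt q$, and
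\item $Z^+_{iT}\cap Q$ is at Hamming distance more than $\sqrt q$ from every
member of $\mathcal B_i$.
\end{enumerate}
On $\mathcal G$, \eqref{eq.sandwich} shows that
$\xi^I_{iT}\cap Q\notin\mathcal B_i$, which gives the required inequality.
It remains to estimate $\P(\mathcal G^c)$.

\medskip\noindent\emph{Step 1: The laws of $Z^\pm$.}
Let $\pi^\pm$ be $\pi$ conditioned on $I\cap\Lambda=V^\pm\cap\Lambda$. The
stationary law of $Z^\pm$ is $\pi^\pm$ conditioned further on
$I\setminus R=V^\pm\setminus R$. Now $\pi^\pm$ is a mixture over the possible
values of $I\setminus R$. Couple the vertices of $Q\setminus\Lambda$ one at a
time, using Proposition~\ref{prop.known}(i). This shows that the
marginals on $Q$ of $\pi^\pm$ and of the stationary law are within
$C|Q|e^{-\kappa(K-M)T}$ in total variation.

By Proposition~\ref{prop.known}(iii), for $s\ge\ep LT$ the law of $Z^\pm_s$ is
within $C|R|^{1/2}e^{-\kappa\ep LT}$ of its stationary law. We can therefore
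choose first $K$ and then $L$ so that
\begin{equation}\label{eq.close}
  \|\P(Z^\pm_s\cap Q\in\cdot)-\pi^\pm_Q\|_{\rm TV}\le\Delta^{-3MT}
  \qquad\text{for }s\ge\ep LT .
\end{equation}

\medskip\noindent\emph{Step 2: Condition {\rm(a)}.}
A geodesic from $V^+\cap\Lambda$ to $V^-\cap\Lambda$ has $|\Lambda|$ steps.
At each step, condition on the unchanged vertices of $\Lambda$ and apply
Proposition~\ref{prop.known}(ii) with $r=0$. This gives
$\sum_u|\pi^+(\eta_u)-\pi^-(\eta_u)|\le C|\Lambda|$. Since
$Z^-_s\preceq Z^+_s$, it follows from \eqref{eq.close} that for $s\ge\ep LT$,
\[
  \E|(Z^+_s\sd Z^-_s)\cap Q|
  =\sum_{u\in Q}|\P(u\in Z^+_s)-\P(u\in Z^-_s)|\le Cq^{1/4}.
\]
So for each $i$, (a) fails with probability at most $Cq^{-1/4}$.

\medskip\noindent\emph{Step 3: Condition {\rm(b)}.}
By Lemma~\ref{lem.energy}, $\pi^+\le C^{|\Lambda|}\pi$. A subset of $Q$ has at
most $(|Q|+1)^{\sqrt q}$ subsets of $Q$ within distance $\sqrt q$. By
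Lemmas~\ref{lem.energy} and \ref{lem.good}(ii), the $\pi^+_Q$-probability of
being within distance $\sqrt q$ of $\mathcal B_i$ is thus at most
\[
  C^{|\Lambda|}\bigl(C(|Q|+1)\bigr)^{\sqrt q}e^{-q}\le e^{-q/2}.
\]
Altogether,
\[
  \P(\mathcal G^c)\le L\bigl(Cq^{-1/4}+e^{-q/2}+\Delta^{-3MT}\bigr)
  \le q^{-1/5}=e^{-\kappa\ep T/10}.\qedhere
\]
\end{proof}

\subsection{Many scales}

The failure probability in Lemma~\ref{lem.scale} is far too large to be
summed over tracks. However, at well separated values of $T$ the lemma uses
disjoint sets of updates, and one successful scale is enough.

\begin{proposition}\label{prop.bipartite}
There is $t_0=t_0(\Delta,\lambda)$ such that $\|A_{t_0}\|\le1/4$ on every
bipartite graph.
\end{proposition}

\begin{proof}
Fix integers $b\ge K/\rho$ and $m\ge20L\Delta/(\kappa\ep^2)$. Put
\[
  T_j:=b^jT\quad(1\le j\le m),\qquad t:=LT_m .
\]
We show that $\|A_t\|\to0$ as $T\to\infty$, uniformly in the graph.

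At \emph{level} $j$, divide $[0,t]$ into \emph{periods} of length $LT_j$, and
divide each period into $L$ \emph{blocks} of length $T_j$. The total number
of blocks does not depend on $T$.

Fix a track $\gamma$ of duration $t$ with at most $T^2$ jumps. For each
period $W$ at level $j$, apply Lemma~\ref{lem.scale}, with $T_j$ in place of
$T$, to the restriction $\gamma_W$. This gives an event $\mathcal G_W$.

These events are mutually independent. Indeed, two periods are either
disjoint in time or nested. If $W'\subset W$ are at levels $j'<j$, then
$\mathcal G_{W'}$ uses only updates in
\[
  B(\gamma_{W'},KT_{j'})\subset B(\gamma_W,\rho T_j),
\]
and $\mathcal G_W$ uses none of those.

Call level $j$ \emph{spoiled} if $\mathcal G_W$ fails for more than a fraction
$\ep$ of its $t/(LT_j)$ periods. By a union bound over sets of periods, this
has probability at most $C\exp(-\kappa\ep^2t/(10L))$. By independence and the
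choice of $m$,
\[
  \P(\text{all levels are spoiled})\le Ce^{-2\Delta t}.
\]

Let $\gamma_{j,i}$ be the piece of $\gamma$ on the block $[iT_j,(i+1)T_j]$. If
level $j$ is not spoiled, then there is a set $S$, containing at least a
fraction $1-2\ep$ of its blocks, such that
\begin{equation}\label{eq.S}
  w(\gamma_{j,i},\xi^I_{iT_j})\le\hat w(\gamma_{j,i})
  \qquad\text{for all }i\in S.
\end{equation}
For fixed $j$ and $S$, consider the event that \eqref{eq.S} holds and that
$\gamma(s)$ is free in $\xi^I_s$ for all $s\le t$. By the Markov property at
the starting times of the blocks, its probability is at most
$\prod_{i\in S}\hat w(\gamma_{j,i})$. Consequently,
\begin{equation}\label{eq.wbound}
  \max_Iw(\gamma,I)\le Ce^{-2\Delta t}
  +\sum_{j=1}^m\sum_S\prod_{i\in S}\hat w(\gamma_{j,i}),
\end{equation}
and the number of terms does not depend on $T$.

We now integrate over tracks. In each product, a block in $S$ contributes a
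matrix of norm at most $e^{-c_0T_j/2}$, by Lemma~\ref{lem.good}(i). Any other
block contributes a matrix of norm at most $e^{\Delta T_j}$. So each product
contributes at most
\[
  \exp\bigl(2\ep\Delta t-(1-2\ep)c_0t/2\bigr)\le e^{-c_0t/4}.
\]
Tracks with more than $T^2$ jumps contribute at most $\psi_t(T^2)$. By
Lemma~\ref{lem.tracks} and \eqref{eq.wbound},
\[
  \|A_t\|\le Ce^{-\Delta t}+Ce^{-c_0t/4}+e^{e\Delta t-T^2}.
\]
Since $t=Lb^mT$, the right-hand side tends to $0$.
\end{proof}

\subsection{Long odd cycles}\label{sec.odd}

\begin{proof}[Proof of Theorem~\ref{thm.contraction}]
Let $r$ be a large integer and put $g:=2r+2$. If $G$ has no odd cycle shorter
than $g$, then each ball of radius $r$ induces a bipartite graph. Let $G'$ be
the graph induced by the ball around $v$, and let $A'_t$ be its matrix. Run
the dynamics on $G$ and on $G'$ with the same updates, restricting the
starting states to $G'$.

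If $\dist(v,u)\le r/2$, the two dynamics agree at $u$ at time $t_0$, unless an
update path of length at least $r/2$ ends at $u$. For such $u$ we get
$A_{t_0}(v,u)\le A'_{t_0}(v,u)+\psi_{t_0}(r/2)$. Using \eqref{eq.speed} for the
other vertices, and Proposition~\ref{prop.bipartite} for $G'$,
\[
  \sum_uA_{t_0}(v,u)\le\frac14
  +\sum_u\psi_{t_0}\bigl(\max\{r/2,\dist(v,u)\}\bigr)\le\frac12,
\]
provided $r=r(\Delta,\lambda)$ is large. Column sums are bounded in the same
way, using the ball around $u$. Thus $\|A_{t_0}\|\le1/2$. Now
\eqref{eq.contraction} follows from $A_{s+t}\le A_sA_t$ and \eqref{eq.speed}.
\end{proof}

\section{Variance bound}\label{sec.variance}

In this section we assume only \eqref{eq.contraction}, and constants depend
only on $\Delta,c_1,C_1$.

\subsection{Two disagreements}

Take a $v$-pair and a $v'$-pair, run all four chains with the same updates,
and let $\D_t$ and $\D'_t$ be the two sets of disagreements. Define the
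symmetric matrix
\[
  B_t(v,v'):=\max\ \E\,\bigl|\{(u,u')\in\D_t\times\D'_t:\
  \dist(u,u')\le2\}\bigr|,
\]
where the maximum is over the two pairs. The following estimate is in the
spirit of the tree-graph bounds of \citet{AN}.

\begin{lemma}\label{lem.two}
We have $\|B_t\|\le Ce^{-ct}$. Also, for fixed $t$, the sum
$\sum_{v'}B_t(v,v')^{1/2}$ is bounded by a constant depending only on $\Delta$
and $t$.
\end{lemma}

\begin{proof}
Write $r:=\dist(v,v')$ and $\ell:=\max\{\dist(v,u),\dist(v',u')\}$. By
\eqref{eq.speed},
\[
  \P(u\in\D_t,\ u'\in\D'_t)\le\psi_t(\ell).
\]
If $\dist(u,u')\le2$, then $\ell\ge r/2-1$. Summing over such $u,u'$ shows that
$B_t(v,v')$ decays faster than any exponential in $r$, uniformly in the
graph and for $t$ in a bounded interval. This proves the second claim, and
it proves the first for bounded $t$.

Choose $t_1$ with $C_1e^{-c_1t_1}\le1/2$. We claim that
\begin{equation}\label{eq.cov}
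  \bigl|\cov\bigl(\one\{u\in\D_{t_1}\},\one\{u'\in\D'_{t_1}\}\bigr)\bigr|
  \le4\psi_{t_1}(\max\{\ell,r/4\}).
\end{equation}
If $\ell\ge r/4$, this follows from \eqref{eq.speed}. Otherwise
$\dist(u,u')>r/2$. Ignoring all updates at distance at least $r/4$ from $u$
changes the first indicator with probability at most $\psi_{t_1}(r/4)$. The
same holds for $u'$ and the second indicator. The two modified indicators
are independent, and \eqref{eq.cov} follows.

Let $\Gamma(v,v')$ be the sum over $u,u'$ of the right-hand side of
\eqref{eq.cov}. Then $\|\Gamma\|\le C$. Apply the Markov property at time $t_1$,
and use \eqref{eq.geodesic} for both pairs. This gives
\begin{align*}
  B_{t_1+t}(v,v')
  &\le\max\sum_{u,u'}\P(u\in\D_{t_1},\ u'\in\D'_{t_1})\,B_t(u,u')\\
  &\le(A_{t_1}B_tA_{t_1}^{\top})(v,v')+\Gamma(v,v')\max_{u,u'}B_t(u,u').
\end{align*}
Each entry of $B_t$ is at most $(\Delta^2+1)\|A_t\|$. Hence
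$\|B_{t_1+t}\|\le\frac14\|B_t\|+Ce^{-c_1t}$, and the first claim follows by
iteration.
\end{proof}

Next we measure the effect of one extra update on a disagreement. Regard
sets as indicator vectors, and define
\[
  H_t(v,v'):=\max\ \P\Bigl(X_t^{\Phi(J)}-X_t^{\Phi(I)}\ne X_t^J-X_t^I\Bigr).
\]
The maximum is over $v$-pairs $(I,J)$ and over the maps $\Phi=\Phi_{v',U}$.

\begin{lemma}\label{lem.second}
We have $\|H_t\|\to0$ as $t\to\infty$, at a rate depending only on
$\Delta,c_1,C_1$.
\end{lemma}

\begin{proof}
The event in the definition of $H_t$ requires one of the two differences to
be non-zero. Since $|\Phi(I)\sd\Phi(J)|\le2$, we get
$H_t(v,v')\le3C_1e^{-c_1t}$. We claim that also
\begin{equation}\label{eq.meet}
  H_t(v,v')\le e^2\sum_{k=0}^\infty B_k(v,v').
\end{equation}
If $\dist(v,v')\le2$, this holds because $B_0(v,v')=1$. Otherwise $\Phi$ makes
the same change to $I$ and to $J$. If it makes no change, the probability is
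zero, so suppose that $(I,\Phi(I))$ is a $v'$-pair.

Put $\D_s:=\D_s(I,J)$ and $\D'_s:=\D_s(I,\Phi(I))$. While these sets are at
distance at least $3$, each neighborhood $N[x]$ misses one of them. Every
update then preserves the identity
\[
  X_s^{\Phi(J)}-X_s^{\Phi(I)}=X_s^J-X_s^I .
\]
So the identity can fail only if there is a first time $\tau$ at which some
$u\in\D_\tau$ and $u'\in\D'_\tau$ are within distance $2$. With conditional
probability at least $e^{-2}$, neither vertex is updated in $(\tau,\tau+1]$,
and the pair is then still present at time $\lceil\tau\rceil$. This proves
\eqref{eq.meet}.

By these two bounds and Lemma~\ref{lem.two},
\[
  \|H_t\|\le\sum_{k=0}^\infty
  \bigl\|\min\{e^2B_k,\,3C_1e^{-c_1t}\}\bigr\|
  \le\sum_{k=0}^\infty\min\bigl\{Ce^{-ck},\,C(k)e^{-c_1t/2}\bigr\},
\]
where the first minimum is taken entrywise. The last sum tends to $0$ by
dominated convergence.
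\end{proof}

\subsection{Proof of Theorem~\ref{thm.variance}}

An early update can affect $X_t$ only if the disagreement that it creates
survives. We insert this rare event into the martingale decomposition of
the variance, and integrate by parts. A related insertion appears in the
constrained Poincar\'e inequality of \citet{MT}.

\begin{proposition}\label{prop.variance}
There is $T=T(\Delta,c_1,C_1)$ such that for all $I$, all $f$ and all $t\ge T$,
\[
  \var_I\bigl(P_Tf(X_{t-T})\bigr)\le\tfrac14\var_I\bigl(f(X_t)\bigr).
\]
\end{proposition}

This implies Theorem~\ref{thm.variance}. Indeed, the variance of the
martingale $P_{t+s-r}f(X_r)$, $0\le r\le t+s$, is non-decreasing in $r$. By the
proposition, it grows by a factor of at least $4$ over each interval of
length $T$.

\begin{proof}[Proof of Proposition~\ref{prop.variance}]
Restrict $\omega$ to times in $[0,t]$. Write points as $a=(v_a,s_a,U_a)$, and
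write $da$ for the intensity measure. For a function $F$ of $\omega$, put
$D_aF:=F(\omega\cup\{a\})-F(\omega)$. We will use the Mecke formula
\[
  \E\sum_{a\in\omega}F(a,\omega)=\int\E\,F(a,\omega\cup\{a\})\,da
\]
and its version for pairs of distinct points \citep[Chapter 4]{LP}.

For $r\ge s_a$, let
\[
  \D^a_r:=X_r(\omega\cup\{a\})\sd X_r(\omega\setminus\{a\})
\]
be the disagreement caused by $a$. Put $\chi_a:=\one\{\D^a_t\ne\varnothing\}$
and
\[
  \alpha_a:=\one\{s_a\le t-T\}
  \bigl[P_{t-s_a}f(\Phi_{v_a,U_a}(X_{s_a-}))-P_{t-s_a}f(X_{s_a-})\bigr].
\]
None of these depends on whether $a\in\omega$. The variable $\alpha_a$ is
bounded and depends only on the points before $s_a$. The $\alpha_a$,
$a\in\omega$, are the jumps of the martingale $P_{t-s}f(X_s)$ up to time $t-T$.
Hence
\begin{equation}\label{eq.martingale}
  \sigma^2:=\var_I\bigl(P_Tf(X_{t-T})\bigr)
  =\E\int\alpha_a^2\,da=\int_0^t\varphi(s)\,ds,
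\end{equation}
where $\varphi(s):=\E\sum_v\int_0^1\alpha_{(v,s,U)}^2\,dU$.

\medskip\noindent\emph{Step 1: Integration by parts.}
Let $F:=f(X_t)$. For $s_a\le t-T$, the conditional mean of $D_aF$, given the
points before $s_a$, is $\alpha_a$. Also $D_aF=\chi_aD_aF$. Define
\[
  \theta_a:=\alpha_a\chi_a,\qquad
  \Theta:=\sum_{a\in\omega}\theta_a-\int\theta_a\,da .
\]
By the Mecke formula, $\E\,\Theta=0$ and
\begin{equation}\label{eq.parts}
  \sigma^2=\E\int\theta_a\,D_aF\,da=\E[F\Theta]
  \le\sqrt{\var_I(F)}\,\sqrt{\E\,\Theta^2}.
\end{equation}
It therefore suffices to show that $\E\,\Theta^2\le\sigma^2/4$.

Expanding the square and using the Mecke formula for pairs gives the
Kabanov--Skorokhod identity
\begin{equation}\label{eq.isometry}
  \E\,\Theta^2=\E\int\theta_a^2\,da
  +2\,\E\iint_{s_a<s_b}D_b\theta_a\,D_a\theta_b\,da\,db .
\end{equation}
Given the points before $s_a$, the probability that $\chi_a=1$ is at most
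$\|A_{t-s_a}\|$. So the first term is at most $C_1e^{-c_1T}\sigma^2$.

\medskip\noindent\emph{Step 2: The accumulated disagreement.}
Let $\nu(da)$ be the sum of $da$ and the counting measure of $\omega$. Define
\[
  Y_r(u):=\int_{s_a<r}|\alpha_a|\,\one\{u\in\D^a_{r-}\}\,\nu(da),\qquad
  y(r):=\E\sum_uY_r(u)^2 .
\]
We claim that
\begin{equation}\label{eq.field}
  \mathcal Y:=\int_0^ty(r)\,dr\le C\sigma^2 .
\end{equation}
Expanding the square,
\[
  y(r)=\E\sum_{a\in\omega:\,s_a<r}\alpha_a^2\,|\D^a_r|
  +2\,\E\iint_{s_a<s_b<r}|\alpha_a\alpha_b|\,|\D^a_r\cap\D^b_r|\,
  \nu(da)\,\nu(db).
\]
The first term is at most $\int_0^r\|A_{r-s}\|\varphi(s)\,ds$.

In the second term, apply the Mecke formula to $b$. This produces two
integrals against $db$, one with $b$ absent from $\omega$ and one with $b$
added. In each, condition on the points before $s_b$. At time $s_b$, the two
chains defining $\D^b$ differ at most at $v_b$. Whether or not $b$ is added,
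the two chains defining $\D^a$ then differ only within distance $1$ of
$\D^a_{s_b-}$. By \eqref{eq.geodesic}, the conditional mean of
$|\D^a_r\cap\D^b_r|$ is therefore at most
\[
  \sum_{u\in\D^a_{s_b-}}(\mathsf NB_{r-s_b})(u,v_b),\qquad
  \text{where }\mathsf N(u,x):=\one\{x\in N[u]\}.
\]
So the second term is at most
\[
  4\,\E\int_{s_b<r}|\alpha_b|\sum_uY_{s_b}(u)\,
  (\mathsf NB_{r-s_b})(u,v_b)\,db .
\]
By Lemma~\ref{lem.two} and the Cauchy--Schwarz inequality,
\[
  y(r)\le C\int_0^re^{-c(r-s)}
  \Bigl(\varphi(s)+\sqrt{y(s)\varphi(s)}\Bigr)\,ds .
\]
Integrating over $r$ gives $\mathcal Y\le C\sigma^2+C\sigma\sqrt{\mathcal Y}$.
Since $\alpha$ is bounded, $\mathcal Y$ is finite, and \eqref{eq.field} follows.

\medskip\noindent\emph{Step 3: The cross term.}
Let $s_a<s_b$. Then
\[
  |D_b\theta_a|=|\alpha_a|\,|D_b\chi_a|,\qquad
  |D_a\theta_b|\le|\alpha_b(\omega)|+|\alpha_b(\omega\cup\{a\})| .
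\]
The last bound depends only on the points before $s_b$, and it vanishes
unless $s_b\le t-T$.

If $D_b\chi_a\ne0$, then adding $b$ changes the vector
$X_t(\omega\cup\{a\})-X_t(\omega)$. Write this vector as a telescoping sum
along a geodesic between the two states at time $s_b-$. Adding $b$ must
change one of its terms. Hence the conditional mean of $|D_b\chi_a|$, given
the points before $s_b$, is at most
\[
  \sum_{u\in\D^a_{s_b-}}H_{t-s_b}(u,v_b).
\]
Now integrate over $a$. In the term containing $\alpha_b(\omega\cup\{a\})$, the
Mecke formula turns this integral into a sum over $a\in\omega$. The second
term of \eqref{eq.isometry} is thus at most
\[
  2\,\E\int|\alpha_b|\sum_uY_{s_b}(u)\,H_{t-s_b}(u,v_b)\,db
  \le2\sigma\sqrt{\mathcal Y}\,\sup_{s\ge T}\|H_s\| .
\]
Combining this with \eqref{eq.field},
\[
  \E\,\Theta^2\le\Bigl(C_1e^{-c_1T}+C\sup_{s\ge T}\|H_s\|\Bigr)\sigma^2 .
\]
By Lemma~\ref{lem.second}, the factor in parentheses is at most $1/4$ when
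$T$ is large. In view of \eqref{eq.parts}, this completes the proof.
\end{proof}

\section{Cut-off}\label{sec.cutoff}

We now prove Theorem~\ref{thm.cutoff}, with $g$ as in
Theorem~\ref{thm.contraction}. Both halves of the proof use the following
form of Chebyshev's inequality.

\begin{lemma}\label{lem.cheb}
For all $h:\Omega\to\mathbb R$, all $I\in\Omega$ and all $t\ge0$,
\[
  |P_th(I)-\pi(h)|\sqrt{1-d_I(t)}
  \le\sqrt{\var_I(h(X_t))}+\sqrt{\var_\pi(h)} .
\]
\end{lemma}

\begin{proof}
The measure $\zeta:=\min\{\P_I(X_t\in\cdot),\pi\}$ has mass $1-d_I(t)$. Apply the
triangle inequality in $L^2(\zeta)$ to the constant function
$(h-\pi(h))-(h-P_th(I))$.
\end{proof}

\subsection{Upper bound}

Here we argue as in \citet{PS26}. Let $f$ be the indicator of a subset of
$\Omega$, and take $h=P_sf$. By Theorems~\ref{thm.contraction} and
\ref{thm.variance}, $\var_I(h(X_t))\le Ce^{-cs}$ for all $t$. Letting
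$t\to\infty$ gives the same bound for $\var_\pi(h)$. Lemma~\ref{lem.cheb},
maximized over $f$, now yields \eqref{eq.window}. Maximizing over $I$ gives
the same inequality for $d$.

Take $t=\tmix$ and then $t=\tmix-s$ in that inequality. Since $d$ is
continuous, we obtain
\[
  d(\tmix+s)\le Ce^{-cs}\quad(s>0),\qquad
  d(\tmix-s)\ge1-Ce^{-cs}\quad(0<s\le\tmix).
\]
The same bounds hold for $d_I$ around $\tmix(I)$. Also, by the coupling
inequality and \eqref{eq.geodesic}, $d(t)\le n\|A_t\|$. Hence
$\tmix\le C\log n$.

\subsection{Lower bound}

It remains to show that $\tmix\ge\frac12\log n-C$, and that
$\tmix(I)\to\infty$ for every sequence of starting states. Define the local
biases
\[
  m_v(I,t):=P_t\eta_v(I)-\pi(\eta_v).
\]
For $h=\sum_v\pm\eta_v$ we have $|\nabla_vP_sh|\le\|A_s\|$. So, as in
\eqref{eq.martingale},
\[
  \var_I(h(X_t))\le n\int_0^t\|A_s\|^2\,ds\le Cn .
\]
This is the analogue of the bound of \citet{LLP} for the magnetization.
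Letting $t\to\infty$ gives $\var_\pi(h)\le Cn$. Choosing the signs suitably in
Lemma~\ref{lem.cheb}, we find that
\begin{equation}\label{eq.bias}
  \sum_v|m_v(I,t)|\le C\sqrt{\frac{n}{1-d_I(t)}} .
\end{equation}

\medskip\noindent\emph{The worst starting state.}
By Lemma~\ref{lem.energy}, $c\le\pi(\eta_v)\le1-c$. The Dirichlet form of
$\eta_v$ is its mean conditional variance given the other vertices, so it
is at most $\var_\pi(\eta_v)$. Jensen's inequality for the spectral measure of
$\eta_v$ gives $\cov_\pi(\eta_v,P_t\eta_v)\ge e^{-t}\var_\pi(\eta_v)$. Therefore
\[
  \sum_I\pi(I)\sum_v|m_v(I,t)|\ge\sum_v\cov_\pi(\eta_v,P_t\eta_v)
  \ge cne^{-t}.
\]
By \eqref{eq.bias}, $1-d(t)\le Ce^{2t}/n$. Hence $\tmix\ge\frac12\log n-C$.

\medskip\noindent\emph{Arbitrary starting states.}
Write $\gen=\sum_x\gen_x$, where $\gen_x$ generates the updates at $x$. The
operator $\gen_x$ has norm at most $2$ for the supremum norm. It annihilates
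functions that do not depend on $x$, and it adds at most $\Delta$ vertices to
the set on which a function depends. Thus
\[
  \|\gen^k\eta_v\|_\infty\le2^k\prod_{j=0}^{k-1}(1+j\Delta)\le(2\Delta)^kk!\,.
\]
This bounds the $k$-th derivative of $m_v(I,\cdot)$ at every $t\ge0$. By Taylor
expansion, the entire function
\[
  \Psi(z):=\frac1n\sum_vm_v(I,z)^2
\]
is bounded by $4$ on the set of complex $z$ within distance $1/(4\Delta)$ of
$[0,\infty)$.

Suppose that $\tmix(I)\le t_*<\infty$ along some sequence of graphs and
starting states with $n\to\infty$. By \eqref{eq.bias}, $\Psi(t)\to0$ for every
real $t\ge t_*$. Vitali's theorem then forces $\Psi(0)\to0$. This is
impossible, since $|m_v(I,0)|\ge c$ for all $v$. Hence $\tmix(I)\to\infty$, and
Theorem~\ref{thm.cutoff} is proved. \qed

\section{Conjectures}\label{sec.conj}

Sections~\ref{sec.variance} and \ref{sec.cutoff} apply to every graph of
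bounded degree on which \eqref{eq.contraction} holds. We used bipartiteness
to control signs in Lemmas~\ref{lem.equilibrium} and \ref{lem.tracks}, and for
the comparison \eqref{eq.sandwich}. Our argument also does not locate the
cut-off. We expect the following for $\lambda<\lambda_c(\Delta)$.
\begin{enumerate}[\upshape(i)]
\item Theorem~\ref{thm.cutoff} remains true with no assumption on odd
cycles.
\item On bipartite graphs, $\tmix$ is within $O(1)$ of the first time $t$ at
which
\[
  \sum_v\bigl(P_t\eta_v(V^+)-P_t\eta_v(V^-)\bigr)^2\le1 .
\]
\citet{LS17} proved the analogous statement for the Ising model at
sufficiently high temperature.
\end{enumerate}

\begin{thebibliography}{99}

\bibitem[Aizenman and Newman(1984)]{AN}
M.~Aizenman and C.~M.~Newman, \emph{Tree graph inequalities and critical
behavior in percolation models}, J. Statist. Phys. \textbf{36} (1984),
107--143.

\bibitem[Anari, Liu and Oveis Gharan(2020)]{ALO}
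N.~Anari, K.~Liu and S.~Oveis Gharan, \emph{Spectral independence in
high-dimensional expanders and applications to the hardcore model},
Proc. FOCS (2020).

\bibitem[Bubley and Dyer(1997)]{BD}
R.~Bubley and M.~Dyer, \emph{Path coupling: a technique for proving rapid
mixing in Markov chains}, Proc. FOCS (1997), 223--231.

\bibitem[Chen, Liu and Vigoda(2020)]{CLV1}
Z.~Chen, K.~Liu and E.~Vigoda, \emph{Rapid mixing of Glauber dynamics up
to uniqueness via contraction}, Proc. FOCS (2020); arXiv:2004.09083.

\bibitem[Chen, Liu and Vigoda(2021)]{CLV2}
Z.~Chen, K.~Liu and E.~Vigoda, \emph{Optimal mixing of Glauber dynamics:
entropy factorization via high-dimensional expansion}, Proc. STOC (2021);
arXiv:2011.02075.

\bibitem[Diaconis and Saloff-Coste(1996)]{DSC}
P.~Diaconis and L.~Saloff-Coste, \emph{Logarithmic Sobolev inequalities
for finite Markov chains}, Ann. Appl. Probab. \textbf{6} (1996), 695--750.

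\bibitem[Efthymiou et al.(2019)]{EHSVY}
C.~Efthymiou, T.~P.~Hayes, D.~\v{S}tefankovi\v{c}, E.~Vigoda and Y.~Yin,
\emph{Convergence of MCMC and loopy BP in the tree uniqueness region for
the hard-core model}, SIAM J. Comput. \textbf{48} (2019), 581--643.

\bibitem[Gross(1975)]{G}
L.~Gross, \emph{Logarithmic Sobolev inequalities}, Amer. J. Math.
\textbf{97} (1975), 1061--1083.

\bibitem[Helffer and Sj\"ostrand(1994)]{HS}
B.~Helffer and J.~Sj\"ostrand, \emph{On the correlation for Kac-like models
in the convex case}, J. Statist. Phys. \textbf{74} (1994), 349--409.

\bibitem[Kondratiev, Kuna and Ohlerich(2013)]{KKO}
Y.~Kondratiev, T.~Kuna and N.~Ohlerich, \emph{Spectral gap for Glauber type
dynamics for a special class of potentials}, Electron. J. Probab.
\textbf{18} (2013).

\bibitem[Last and Penrose(2017)]{LP}
G.~Last and M.~Penrose, \emph{Lectures on the Poisson Process}, Cambridge
University Press, 2017.

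\bibitem[Levin, Luczak and Peres(2010)]{LLP}
D.~A.~Levin, M.~J.~Luczak and Y.~Peres, \emph{Glauber dynamics for the
mean-field Ising model: cut-off, critical power law, and metastability},
Probab. Theory Related Fields \textbf{146} (2010), 223--265.

\bibitem[Lubetzky and Sly(2014)]{LS14}
E.~Lubetzky and A.~Sly, \emph{Cutoff for general spin systems with
arbitrary boundary conditions}, Comm. Pure Appl. Math. \textbf{67} (2014),
982--1027.

\bibitem[Lubetzky and Sly(2017)]{LS17}
E.~Lubetzky and A.~Sly, \emph{Universality of cutoff for the Ising model},
Ann. Probab. \textbf{45} (2017), 3664--3696.

\bibitem[Martinelli and Toninelli(2019)]{MT}
F.~Martinelli and C.~Toninelli, \emph{Towards a universality picture for
the relaxation to equilibrium of kinetically constrained models}, Ann.
Probab. \textbf{47} (2019), 324--361.

\bibitem[Mossel and Sly(2013)]{MS}
E.~Mossel and A.~Sly, \emph{Exact thresholds for Ising--Gibbs samplers on
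general graphs}, Ann. Probab. \textbf{41} (2013), 294--328.

\bibitem[Mossel, Weitz and Wormald(2009)]{MWW}
E.~Mossel, D.~Weitz and N.~Wormald, \emph{On the hardness of sampling
independent sets beyond the tree threshold}, Probab. Theory Related Fields
\textbf{143} (2009), 401--439.

\bibitem[Pedrotti and Salez(2025)]{PS25}
F.~Pedrotti and J.~Salez, \emph{A new cutoff criterion for non-negatively
curved chains}, arXiv:2501.13079 (2025).

\bibitem[Pedrotti and Salez(2026)]{PS26}
F.~Pedrotti and J.~Salez, \emph{The local product condition implies
cutoff}, arXiv:2607.05345 (2026).

\bibitem[Salez(2025)]{S}
J.~Salez, \emph{Modern aspects of Markov chains: entropy, curvature and the
cutoff phenomenon}, arXiv:2508.21055 (2025).

\bibitem[Weitz(2006)]{W}
D.~Weitz, \emph{Counting independent sets up to the tree threshold},
Proc. STOC (2006), 140--149.

\end{thebibliography}

\end{document}
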